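# Bootstrap Inference for Functionals of Covariance Operators in the Proportional Regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_1,\dots,X_n$ be independent copies of a random vector $X$ in a separable Hilbert space, and let $\Sigma=\mathbb E(X\otimes X)$. We construct confidence intervals for $g(\Sigma)$, where $g$ is any functional holomorphic in an operator norm neighborhood of $\Sigma$, when the effective rank ${\bf r}(\Sigma)$ is comparable to $n$. In this regime both the plug-in estimator and the usual bootstrap fail. We use a single bootstrap with bounded complex weights whose moments are $1,0,0,\dots$. The mean of the replicates is a $\sqrt n$-consistent, asymptotically normal estimator with bias $O(n^{-3/2})$. *Minus* their variance, computed without conjugation, consistently estimates its variance. The resulting intervals are valid for ${\bf r}(\Sigma)\le\gamma n$, with a constant $\gamma>0$, uniformly over sub-Gaussian distributions and over a class with finitely many moments. No independence of coordinates, rotation invariance or sparsity is assumed, and the number of replicates may grow arbitrarily slowly. Principal components and misspecified linear regression are special cases, and the order $n$ cannot be increased. We also prove Koltchinskii's conjecture that the Gaussian bootstrap chain gives optimal bias reduction in terms of effective rank.

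## 1. Introduction

Let $X$ be a random vector in a real separable Hilbert space $\mathbb H$, with $\Sigma:=\mathbb E(X\otimes X)$, and let $X_1,\dots,X_n$ be independent copies of $X$. Entries of the precision matrix, linear forms of principal components and regression coefficients are all smooth functionals $g(\Sigma)$. In high dimension, the main obstacle to inference about them is bias.

Koltchinskii [13] showed that the iterated bootstrap removes enough bias for efficient estimation of $\langle f(\Sigma),B\rangle$, provided $X$ is Gaussian, $\Sigma$ is well conditioned and the dimension is at most $n^\alpha$ with $\alpha<1$. Later work removed the first two conditions by using other estimators, but kept the dimension of smaller order than $n$. The methods available when the two are proportional rest on structural assumptions, such as independent coordinates or a correctly specified linear model. This paper gives a general method for that regime which needs no such structure.

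We write $A\lesssim B$ if $A\le CB$, with subscripts listing the parameters on which $C$ may depend. Operators and multilinear forms carry the operator norm $\|\cdot\|$, and $\|B\|_1$ is the nuclear norm. For a random element $\xi$ of a normed space, $\|\xi\|_{L_p}:=(\mathbb E\|\xi\|^p)^{1/p}$. We put $(n)_k:=n(n-1)\cdots(n-k+1)$. Throughout, $n\ge3$ and
$$m:=\lceil 3\log n\rceil,\qquad q:=8m .$$

### 1.1 Sample covariance and moment assumptions

Let $\hat\Sigma:=n^{-1}\sum_i X_i\otimes X_i$ and ${\bf r}(\Sigma):={\rm tr}(\Sigma)/\|\Sigma\|$. Call $X$ *$K$-sub-Gaussian* if $\|\langle X,u\rangle\|_{\psi_2}\le K\|\langle X,u\rangle\|_{L_2}$ for all $u$. For such vectors, Koltchinskii and Lounici [17] proved a tail bound that integrates to
$$\|\hat\Sigma-\Sigma\|_{L_p}\lesssim_K\|\Sigma\|\Bigl(\sqrt{\frac{{\bf r}(\Sigma)+p}{n}}\vee\frac{{\bf r}(\Sigma)+p}{n}\Bigr),\qquad p\ge1. \tag{1.1}$$
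Centering of $X$ is not needed, since a random sign does not change $X\otimes X$. The bound also holds for centered Gaussian vectors in a separable Banach space, with ${\bf r}(\Sigma):=\mathbb E\|X\|^2/\|\Sigma\|$.

Our main theorem concerns a general mean. Let $W,W_1,\dots,W_n$ be i.i.d. in a real separable Banach space $E$, with mean $\theta$ and sample mean $\bar W$. Put $Y:=W-\theta$ and $Y_i:=W_i-\theta$. The complexification $E_{\mathbb C}$ is given any complex norm with $\|x\|\vee\|y\|\le\|x+iy\|\le\|x\|+\|y\|$. In the covariance problem, $W=X\otimes X$, $E$ is the space of compact self-adjoint operators, and both norms are operator norms.

**Assumption 1.** For some $\varepsilon,\nu>0$:

(i) $\|\bar W-\theta\|_{L_q}\le\varepsilon$;

(ii) $\|A[Y,\dots,Y]\|_{L_4}\le\nu(n\varepsilon)^{k-1}\|A\|$ for all $1\le k\le q$ and all bounded real $k$-linear forms $A$ on $E$.

For $k=1$, part (ii) is a weak fourth moment condition. For $k\ge2$, it limits the influence of a single observation.

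**Proposition 1.** *Assumption 1 holds for $W=X\otimes X$, with $\nu=C_K\|\Sigma\|$ and $\varepsilon=C_K\|\Sigma\|\bigl(\sqrt{r/n}\vee r/n\bigr)$, in each of the following cases.*

*(a) $X$ is $K$-sub-Gaussian and $r:={\bf r}(\Sigma)\vee q$.*

*(b) $\mathbb H=\mathbb R^d$, $100\vee\sqrt n\le d\le n/2$ and $r:=d$. The matrix $\Sigma$ is invertible, and $\xi:=\Sigma^{-1/2}X$ satisfies $\|\xi\|^2\le Kd$ a.s. and $\mathbb E\langle\xi,u\rangle^{20}\le K$ for all unit vectors $u$.*

### 1.2 Overview of main results

Let $\zeta_1,\dots,\zeta_n$ be independent of the data and distributed as i.i.d. copies of $\zeta=2e^{i\phi}$, where $\phi$ has density $(1+\cos\phi)/(2\pi)$ on $[-\pi,\pi]$. Then
$$|\zeta|=2,\qquad \mathbb E\zeta=1,\qquad \mathbb E\zeta^j=0\quad(j\ge2). \tag{1.2}$$
Thus $\mathbb E(\zeta-1)^2=-1$, whereas the usual bootstrap weights give $+1$. Define
$$\theta^*:=\frac{\sum_i\zeta_iW_i}{\sum_i\zeta_i}.$$
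Draw the weights $R\ge2$ times independently. Let $g_1^*,\dots,g_R^*$ be the resulting values of $g(\theta^*)$, and let $g^*_{\rm av}$ be their average. Our estimators are
$$\hat g:={\rm Re}\,g^*_{\rm av},\qquad \hat\sigma^2:=-\frac{n}{R-1}\,{\rm Re}\sum_{b=1}^R(g^*_b-g^*_{\rm av})^2. \tag{1.3}$$
In words, $\hat\sigma^2/n$ is the sample variance of the imaginary parts of the replicates minus that of their real parts.

**Theorem 1.** *There is a numerical constant $c>0$ with the following property. Suppose Assumption 1 holds with $\varepsilon\le c\rho$ and $\nu\le\Lambda\rho$. Let $g:E_{\mathbb C}\to\mathbb C$ be a Borel function with $|g-g(\theta)|\le M$. Suppose $g$ is holomorphic in the ball $\{x:\|x-\theta\|<\rho\}$ and real at the real points of this ball. Define*
$$\sigma^2:=\sum_{k=1}^m\frac{(n)_k}{k!\,n^{2k-1}}\,\mathbb E\bigl(D^kg(\theta)[Y_1',\dots,Y_k']\bigr)^2, \tag{1.4}$$
*where the $Y_j'$ are independent copies of $Y$. Then, with constants depending only on $\Lambda$ and $M$, we have $\sigma\lesssim1$ and*
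$$|\mathbb E\hat g-g(\theta)|\lesssim n^{-3/2},\qquad \bigl|n\mathbb E(\hat g-g(\theta))^2-\sigma^2\bigr|\lesssim R^{-1}+n^{-1}, \tag{1.5}$$
$$\|\hat\sigma^2-\sigma^2\|_{L_2}\lesssim R^{-1/2}+n^{-1/2}, \tag{1.6}$$
$$\sqrt n\,\bigl\|\hat g-g(\theta)-Dg(\theta)[\bar W-\theta]\bigr\|_{L_2}\lesssim\varepsilon/\rho+R^{-1/2}+n^{-1}. \tag{1.7}$$
*If moreover $\sigma\ge\sigma_0>0$, then*
$$\sup_{x\in\mathbb R}\Bigl|\mathbb P\Bigl\{\frac{\sqrt n(\hat g-g(\theta))}{\hat\sigma}\le x\Bigr\}-\Phi(x)\Bigr|\lesssim_{\Lambda,M,\sigma_0}n^{-1/5}+R^{-1/3}, \tag{1.8}$$
*where $\Phi$ is the standard normal distribution function and the ratio is set to zero if $\hat\sigma^2\le0$.*

*If $R\le n^2$, bound (1.8) holds whatever the values of $g$ outside the ball.*

By the last claim, the interval $\hat g\pm z_{\alpha/2}\hat\sigma/\sqrt n$ can be computed without knowing $\rho$, $M$, $\varepsilon$ or $\nu$. Its cost is $R$ evaluations of $g$. Combining the theorem with Proposition 1 gives the following.

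**Corollary 1.** *Given $K,a,\rho>0$, there is $\gamma>0$ with the following property. Let $X$ be as in Proposition 1, with $\|\Sigma\|\le a$ and $r\le\gamma n$. Then the conclusions of Theorem 1 hold for every $g$ satisfying its hypotheses at $\theta=\Sigma$, uniformly over these distributions and functionals. Any prescribed $\gamma<\infty$ is allowed if $\rho$ is large enough in terms of $K,a,\gamma$.*

The first term of (1.4) is the classical variance ${\rm Var}(Dg(\theta)[W])$. If $r=o(n)$ and $R\to\infty$, then (1.7) shows that $\hat g$ is asymptotically linear with the efficient influence function of the nonparametric model. If $r$ is proportional to $n$, terms of all orders contribute to (1.4), and $\hat\sigma^2$ estimates their sum.

The idea of the proof is as follows. By (1.2), averaging over the weights deletes every term of the Taylor expansion of $g$ in which some observation occurs twice. The remaining nonconstant terms are centered. Applied to $g^2$, the same operation estimates $g(\theta)^2$ almost without bias, and subtracting this from the square of the first estimator gives the variance. Because the weights are bounded, the term of order $k$ costs only a factor $C^k$, and no logarithms are lost.

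**Example 1 (functions of $\Sigma$).** Let $g(S)=\langle f(S),B\rangle$, where $B$ is real, self-adjoint and $\|B\|_1\le1$. Let $f$ be holomorphic, bounded by $1$ and real on the real axis in the $3\rho$-neighborhood of the spectrum of $\Sigma$. If $\|S-\Sigma\|<\rho$, then $\|(z-S)^{-1}\|\le1/\rho$ for $z$ at distance $2\rho$ from this spectrum. Cauchy's formula then gives $M\lesssim1+\|\Sigma\|/\rho$. This covers the precision matrix and spectral projections of any rank.

**Example 2 (principal components).** Let the top eigenvalue of $\Sigma$ be simple, with unit eigenvector $e$. Fix its sign by a unit vector $v$ with $\langle e,v\rangle\ge1/2$. Let $\Pi(S)$ be the Riesz projection for the eigenvalue of $S$ with largest real part. For a unit vector $u$, the functional $\langle\Pi(S)v,u\rangle/\langle\Pi(S)v,v\rangle^{1/2}$ equals $\langle e,u\rangle$ at $S=\Sigma$. It is bounded and holomorphic when $\rho$ is a small multiple of the spectral gap.

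In [16] it is suggested that asymptotically normal estimators of $\langle e,u\rangle$, with a larger variance, might exist when ${\bf r}(\Sigma)=o(n)$ fails. Corollary 1 provides them for ${\bf r}(\Sigma)\le\gamma n$.

**Example 3 (regression without a linear model).** Let $X=(Z,y)$ with $Z\in\mathbb R^d$. Put $\Sigma_Z:=\mathbb EZZ^\top$, $\beta:=\Sigma_Z^{-1}\mathbb E(Zy)$, $\eta:=y-\langle\beta,Z\rangle$ and $\tau^2:=\mathbb E\eta^2>0$. The replicates of $\langle u,\beta\rangle$ are obtained from
$$\beta^*=\Bigl(\sum_i\zeta_iZ_iZ_i^\top\Bigr)^{-1}\sum_i\zeta_iZ_iy_i .$$
The vector $(\Sigma_Z^{-1/2}Z,\eta/\tau)$ has second moment $I$. In these coordinates, $\langle u,\beta^*-\beta\rangle$ is a fixed multiple of $g(\theta^*)$, where $g(S)=\langle v,S_{11}^{-1}S_{12}\rangle$ and $\|v\|=1$. We may take $\rho=1/2$ and $M=1$.

Suppose $X$ is as in Proposition 1, $R\le n^2$, and the sandwich variance is nondegenerate:
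$$\mathbb E\bigl[\langle\Sigma_Z^{-1}u,Z\rangle^2\eta^2\bigr]\ge\sigma_0^2\tau^2\langle\Sigma_Z^{-1}u,u\rangle.$$
Then (1.8) holds for $d\le\gamma n$ and large $n$, where $\gamma$ depends only on $K$. Nothing further is assumed about $\mathbb E(y\mid Z)$, ${\rm Var}(y\mid Z)$ or the eigenvalues of $\Sigma_Z$.

The next bound shows that both ranges, $r=O(n)$ and $r=o(n)$, are of the right order.

**Proposition 2.** *Let $X\sim N(0,\Sigma)$ in $\mathbb R^d$, $d\ge2$. Let $g(S)=\langle(S-I)^2u,u\rangle$ with $\|u\|=1$. For $0<\delta\le1/2$,*
$$\inf_T\sup_{\|\Sigma-I\|\le\delta}\|T-g(\Sigma)\|_{L_2}\ge\frac15\Bigl(\delta^2\wedge\frac{\sqrt{d-1}}{n}\Bigr),$$
*where the infimum is over all estimators.*

Thus the rate $n^{-1/2}$ is impossible if $d/n\to\infty$. The classical variance is $O(\delta^2)$ on this set, so it cannot be attained uniformly unless $d=o(n)$.

Our second theorem concerns finite smoothness and the estimator of [13]. Let $X\sim N(0,\Sigma)$ take values in a separable Banach space $F$. Let $g$ be a real functional on the symmetric operators $F^*\to F$. Define
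$$\mathcal Tg(\Sigma):=\mathbb E_\Sigma g(\hat\Sigma),\qquad \mathcal B:=\mathcal T-\mathcal I,\qquad g_k:=\sum_{j=0}^k(-\mathcal B)^jg.$$
We write $\|g\|_{C^s}\le1$ if $g$ and its derivatives of order less than $s$ are bounded by $1$, and the last of these derivatives is Hölder of order $s-\lceil s\rceil+1$ with constant $1$.

The analysis of $g_k(\hat\Sigma)$ in terms of effective rank was left open in [13]. In [14, Section 1.3] it was conjectured that this estimator obeys the dimension-free bounds proved there for the jackknife.

**Theorem 2.** *Let $\|g\|_{C^s}\le1$ with $s>1$, and put $\omega:=(s-1)\wedge1$. Suppose $\|\Sigma\|\le a$ and $r:={\bf r}(\Sigma)\le n$. Then for all $k\ge0$ and $1\le p\le n$,*
$$\bigl\|g_k(\hat\Sigma)-g(\Sigma)-Dg(\Sigma)[\hat\Sigma-\Sigma]\bigr\|_{L_p}\lesssim_{a,s,k}\sqrt{\frac pn}\Bigl(\frac{r+p}{n}\Bigr)^{\omega/2}+\Bigl(\frac rn\Bigr)^{s/2}+\Bigl(\frac rn\Bigr)^{k+1}.$$

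For $k\ge s/2-1$, the $L_2$-error is therefore $O(n^{-1/2}+(r/n)^{s/2})$, which is the minimax rate of [14]. If also $r=o(n^{1-1/s})$, the remainder is $o(n^{-1/2})$, which gives asymptotic normality and efficiency. This proves the conjecture, with about half as many iterations as are used in [13].

**Remark.** The constant $c$ in Theorem 1 is small and has not been optimized. We do not determine the largest admissible $\gamma$ for a given functional. Nor do we claim that (1.4) is the least possible variance when $r$ is proportional to $n$.

### 1.3 Related results

The iterated bootstrap goes back to Hall and Martin [10]. It was analyzed for high-dimensional normal models in [13, 18]. Dimension-free bounds were obtained for the jackknife in [14], and for Taylor expansions with sample splitting in [15]. Zhou, Li and Zhang [26] used corrections by degenerate $U$-statistics.

The closest result is due to Chang and Kuchibhotla [2]. They treat means in Banach spaces, and prove asymptotic normality for precision matrices and misspecified regression when $d\log^2(en)=o(n)$. They need only fourth moments, so our tail assumptions are stronger than theirs. In all of these results the limiting variance is the classical one, and by Proposition 2 this confines them, in general, to $r=o(n)$.

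In the proportional regime, El Karoui and Purdom [5, 6] showed that the usual bootstrap is inconsistent for regression and for spectral statistics. The estimators of Girko [7] and Mestre [20], and the bootstrap schemes of [4, 19], rely on the Marchenko–Pastur equation and on conditions under which it holds. The variance estimator of [1] requires an approximately correct linear model. To our knowledge, Theorem 1 is the first general result on inference in this regime without such structure.

Several ingredients have precedents. Stefanski [24] removed bias caused by Gaussian errors of known variance by adding imaginary noise. Normalized i.i.d. weights appear in Rubin's Bayesian bootstrap [23]. Extracting the multilinear part of a polynomial by random signs or phases is familiar from formulas for the permanent [8]. The hybrid argument in Lemma 5 is of the kind used by Chatterjee [3]. The expansion of Wishart moments over pairings in Section 7 is classical [9], and Proposition 2 uses Ingster's mixture method [12].

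## 2. Holomorphic functionals and weighted sums

In Sections 2–5 we rescale so that $\rho=M=1$ and $g(\theta)=0$. Thus $\varepsilon\le c$ and $\nu\le\Lambda$. The letter $C$ denotes numerical constants, while $\lesssim$ may depend on $\Lambda$. We take $c$ so small that every series $\sum_k(C\varepsilon)^k$ below has ratio at most $1/e$.

By the Cauchy estimates and the polarization inequality [22],
$$g(\theta+x)=\sum_{k\ge1}P_k(x)\quad(\|x\|<1),\qquad P_k(x)=A_k[x,\dots,x],$$
where $A_k=D^kg(\theta)/k!$, $|P_k(x)|\le\|x\|^k$ and $\|A_k\|\le e^k$. The forms $A_k$ are real on $E^k$. Put $P:=\sum_{k\le m}P_k$. Then
$$|g(\theta+x)-P(x)|\le2(2\|x\|)^m,\qquad x\in E_{\mathbb C}. \tag{2.1}$$
For $\|x\|\le1/2$ this follows from the series. Otherwise it follows from the bound $1+\sum_{k\le m}\|x\|^k$.

Both $P$ and $P^2$ are sums of homogeneous polynomials of degrees $1\le k\le2m$, given by $k$-linear forms of norm at most $C^k$.

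Call $w\in\mathbb C^n$ *admissible* if $\max_i|w_i|\le2$. Put $S(w):=n^{-1}\sum_iw_iY_i$, and let $w^{-j}$ be $w$ with its $j$-th coordinate replaced by zero. For admissible $w$,
$$\|S(w)\|_{L_q}\le8\varepsilon. \tag{2.2}$$
Indeed, for $w\in\{0,1\}^n$ the norm is at most $\varepsilon$, by the conditional Jensen inequality. By convexity the same holds on $[0,1]^n$. Now split the real and imaginary parts of $w$ into positive and negative parts.

## 3. Concentration bounds for polynomials of weighted sums

All weights in this section are nonrandom.

**Lemma 1.** *Let $1\le k\le2m$, let $w_1,\dots,w_k$ be admissible vectors, and let $A$ be a $k$-linear map on $E_{\mathbb C}$ with $\|A\|\le1$. Put*
$$\Delta_j:=A[S(w_1),\dots,S(w_k)]-A[S(w_1^{-j}),\dots,S(w_k^{-j})].$$
*(a) If $A$ is scalar valued, then $\|\Delta_j\|_{L_4}\lesssim n^{-1}(10\varepsilon)^{k-1}$.*

*(b) If $A$ takes values in a Hilbert space, then $\|\Delta_j\|_{L_2}\lesssim n^{-1/2}(10\varepsilon)^{k-1}$.*

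*Proof.* By multilinearity, $\Delta_j$ is a sum over nonempty sets $J\subset\{1,\dots,k\}$. If $|J|=b$, the corresponding term is $n^{-b}A_J[Y_j,\dots,Y_j]$ times a scalar of modulus at most $2^b$. Here $A_J$ is obtained by putting $S(w_l^{-j})$ in each slot $l\notin J$. It is independent of $Y_j$. By (2.2) and Hölder's inequality, $\|A_J\|_{L_4}\le(8\varepsilon)^{k-b}$.

For (a), apply Assumption 1(ii) conditionally to the real and imaginary parts of $A_J$. This gives
$$\|\Delta_j\|_{L_4}\le\frac{2\nu}{n\varepsilon}\sum_{b\ge1}\binom kb(2\varepsilon)^b(8\varepsilon)^{k-b}\le\frac{2\nu}{n\varepsilon}(10\varepsilon)^k.$$

For (b), apply the assumption to the real $2b$-linear form ${\rm Re}\langle A_J[\cdot],A_J[\cdot]\rangle$. This gives
$$\mathbb E\|n^{-b}A_J[Y_j,\dots,Y_j]\|^2\le\frac{\nu}{n}\,\varepsilon^{2b-1}(8\varepsilon)^{2(k-b)}.$$
Summing over $J$ yields $\|\Delta_j\|_{L_2}\le(\nu/(n\varepsilon))^{1/2}(10\varepsilon)^k$. Since $\varepsilon\le1$, the claim follows. ∎

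We will use a standard consequence of Burkholder's inequality. Let $H$ be a function of $n$ independent variables, and let $H_j$ be any function not depending on the $j$-th one. Then
$$\|H-\mathbb EH\|_{L_4}\le C\sqrt n\,\max_j\|H-H_j\|_{L_4}, \tag{3.1}$$
because the $j$-th Doob martingale difference of $H$ has $L_4$-norm at most $2\|H-H_j\|_{L_4}$.

**Lemma 2.** *For each $i\le n$, let $w^{(i)}$ and $v^{(i)}$ be admissible vectors with zero $i$-th coordinate. Put*
$$T_i:=DP(S(w^{(i)}))[Y_i]\cdot DP(S(v^{(i)}))[Y_i].$$
*Let $\mathbb E_i$ denote integration over $Y_i$. Then each factor of $T_i$ has $L_4$-norm $\lesssim1$, and*
$$\|\mathbb E_iT_i-\mathbb ET_i\|_{L_2}\lesssim n^{-1/2},\qquad \Bigl\|\frac1n\sum_i(T_i-\mathbb ET_i)\Bigr\|_{L_2}\lesssim n^{-1/2}.$$

*Proof.* We have $DP(x)[Y]=\sum_{k\le m}kA_k[x,\dots,x,Y]$. The first claim follows from (2.2) and Assumption 1(ii) for linear forms, since $S(w^{(i)})$ and $S(v^{(i)})$ are independent of $Y_i$.

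For $k,l\le m$, consider the multilinear map
$$(x_1,\dots,x_{k-1},x_1',\d,x_{l-1}')\mapsto kl\,A_k[x_1,\dots,x_{k-1},Y]\,A_l[x_1',\dots,x_{l-1}',Y],$$
regarded as taking values in the Hilbert space of square integrable functions of $Y$. Its norm is at most $4\nu^2kl\,e^{k+l}$. Its expectation over $Y$ is a scalar form with the same bound. The term $k=l=1$ does not depend on the sums $S(\cdot)$. Apply Lemma 1(a) and (3.1) to the other scalar forms and sum over $k,l$. This proves the bound on $\mathbb E_iT_i-\mathbb ET_i$.

Put $D_i:=T_i-\mathbb E_iT_i$. For $j\ne i$, define $D_i^j$ in the same way, with the $j$-th weights set to zero. Lemma 1(b), summed over $k,l$, gives $\|D_i-D_i^j\|_{L_2}\lesssim n^{-1/2}$.

The variable $D_i^j$ does not depend on $Y_j$, and $\mathbb E_iD_i=\mathbb E_iD_i^j=0$. Hence, for $i\ne j$,
$$\bigl|\mathbb ED_i\overline{D_j}\bigr|=\bigl|\mathbb E(D_i-D_i^j)\overline{(D_j-D_j^i)}\bigr|\lesssim n^{-1}.$$
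Since $\mathbb E|D_i|^2\lesssim1$, we get $\|n^{-1}\sum_iD_i\|_{L_2}\lesssim n^{-1/2}$. Together with the previous bound, this proves the last claim. ∎

## 4. Complex weights, bias reduction and variance estimation

Let $\mathbb E^*$ denote expectation over the weights. Write
$$S:=S(\zeta),\qquad \kappa:=n^{-1}\sum_i\zeta_i,\qquad g^*:=g(\theta^*)=g(\theta+S/\kappa).$$
For a polynomial $H$, put $\mathcal UH:=\mathbb E^*H(S)$. If $H(x)=A[x,\dots,x]$ has degree $k\ge1$, then (1.2) gives
$$\mathcal UH=n^{-k}\sum_{i_1,\dots,i_k\ {\rm distinct}}A[Y_{i_1},\dots,Y_{i_k}]. \tag{4.1}$$
Terms with different index sets are centered and orthogonal. Consequently $\mathcal UP$ is real, and
$$\mathbb E\,\mathcal UP=\mathbb E\,\mathcal U(P^2)=0,\qquad n\mathbb E(\mathcal UP)^2=\sigma^2. \tag{4.2}$$

**Lemma 3.** *If $H(x)=A[x,\dots,x]$ has degree $1\le k\le2m$, then*
$$\|H(S)\|_{L_4}\lesssim n^{-1/2}(10\varepsilon)^{k-1}\|A\|.$$

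*Proof.* By (4.1), $H(S)$ is centered. Apply (3.1) to the independent pairs $(\zeta_j,Y_j)$, with $H_j=H(S(\zeta^{-j}))$, and use Lemma 1(a) conditionally on the weights. ∎

**Lemma 4.** *We have $\|g^*\|_{L_4}\lesssim n^{-1/2}$ and*
$$\|\mathbb E^*g^*-\mathcal UP\|_{L_4}\lesssim n^{-3/2},\qquad \|\mathbb E^*(g^*)^2-\mathcal U(P^2)\|_{L_2}\lesssim n^{-3/2}.$$

*Proof.* Let $\chi$ be the indicator of the event $\{|\kappa-1|\le1/2\}$. By Hoeffding's inequality, $\mathbb P\{\chi=0\}\le4e^{-n/C}$. Hence (2.1) and (2.2) give
$$\|g^*-\chi P(S/\kappa)\|_{L_4}\le\mathbb P\{\chi=0\}^{1/4}+2(32\varepsilon)^m\lesssim n^{-3}. \tag{4.3}$$
By Lemma 3,
$$\|\chi P(S/\kappa)\|_{L_4}\le\sum_k2^k\|P_k(S)\|_{L_4}\lesssim n^{-1/2}.$$
This proves the first claim. It also shows that $\|(g^*)^2-\chi P^2(S/\kappa)\|_{L_2}\lesssim n^{-3}$.

It remains to remove the normalization by $\kappa$. Let $H$ be homogeneous of degree $1\le k\le2m$. By (1.2), the expectation $\mathbb E^*(\kappa\zeta_{i_1}\cdots\zeta_{i_k})$ vanishes if an index is repeated, and equals $1-k/n$ otherwise. Therefore
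$$\mathbb E^*[(\kappa-1)H(S)]=-\frac kn\,\mathcal UH.$$
Moreover,
$$|\chi\kappa^{-k}-1+k(\kappa-1)|\le C^k|\kappa-1|^2.$$
This is Taylor's formula when $\chi=1$, and it follows from $|\kappa-1|>1/2$ when $\chi=0$. Since $\mathbb E|\kappa-1|^4\le Cn^{-2}$, the Cauchy–Schwarz inequality gives
$$\bigl|\mathbb E^*[\chi H(S/\kappa)]-\mathcal UH\bigr|\le\frac{C^k}{n}\bigl(\mathbb E^*|H(S)|^2\bigr)^{1/2}.$$
Apply this to the homogeneous parts of $P$ and of $P^2$, and sum using Lemma 3. ∎

**Lemma 5.** *Let $V:=(\mathcal UP)^2-\mathcal U(P^2)$. Then $\|nV-\sigma^2\|_{L_2}\lesssim n^{-1/2}$.*

*Proof.* Fix the data and put $G(w):=P(S(w))$. Let $\zeta'$ be an independent copy of the weight vector $\zeta$, and let
$$\zeta^{[i]}:=(\zeta_1',\dots,\zeta_i',\zeta_{i+1},\dots,\zeta_n).$$
Telescoping gives
$$V=\sum_{i=1}^n\mathbb E^*\bigl[G(\zeta)\bigl(G(\zeta^{[i]})-G(\zeta^{[i-1]})\bigr)\bigr].$$
In the $i$-th term, condition on all weights except $\zeta_i$ and $\zeta_i'$. Write
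$$G(\zeta)=\sum_ja_j\zeta_i^j,\qquad G(\zeta^{[i]})=\sum_jb_j(\zeta_i')^j,\qquad G(\zeta^{[i-1]})=\sum_jb_j\zeta_i^j.$$
By (1.2), the conditional expectation equals
$$(a_0+a_1)(b_0+b_1)-(a_0b_0+a_0b_1+a_1b_0)=a_1b_1.$$
Here $a_1=n^{-1}DP(S(\zeta^{-i}))[Y_i]$, and $b_1$ is the same expression with $\zeta^{[i]}$ in place of $\zeta$. Thus
$$nV=\mathbb E^*\,\frac1n\sum_iT_i,$$
where $T_i$ is as in Lemma 2, with $w^{(i)}=\zeta^{-i}$ and $v^{(i)}=(\zeta^{[i]})^{-i}$.

The bound of Lemma 2 is uniform in the weights. Minkowski's inequality therefore gives $\|nV-\mathbb E(nV)\|_{L_2}\lesssim n^{-1/2}$. Finally, $\mathbb E(nV)=\sigma^2$ by (4.2). ∎

## 5. Normal approximation bounds

We use the following theorem of Heyde and Brown [11]. If $d_1,\dots,d_n$ are real martingale differences with $\sum_i\mathbb Ed_i^2=1$, then
$$\sup_x\Bigl|\mathbb P\Bigl\{\sum_id_i\le x\Bigr\}-\Phi(x)\Bigr|\le C\Bigl(\sum_i\mathbb Ed_i^4+\mathbb E\Bigl|\sum_i\mathbb E(d_i^2\mid\mathcal F_{i-1})-1\Bigr|^2\Bigr)^{1/5}.$$

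**Lemma 6.** *If $\sigma\ge\sigma_0$, then*
$$\sup_x\bigl|\mathbb P\{\sqrt n\,\mathcal UP/\sigma\le x\}-\Phi(x)\bigr|\lesssim_{\sigma_0}n^{-1/5}.$$

*Proof.* Let $\mathcal F_i$ be generated by $Y_1,\dots,Y_i$, and let $\zeta^{<i}:=(\zeta_1,\dots,\zeta_{i-1},0,\dots,0)$. Group the terms of (4.1) by their largest index. This writes $\sqrt n\,\mathcal UP/\sigma$ as the sum of the real martingale differences
$$d_i=\frac1{\sigma\sqrt n}\,\mathbb E^*DP(S(\zeta^{<i}))[Y_i].$$
By Lemma 2, $\sum_i\mathbb Ed_i^4\lesssim_{\sigma_0}n^{-1}$.

Next, $\mathbb E(d_i^2\mid\mathcal F_{i-1})=(n\sigma^2)^{-1}\mathbb E^*\mathbb E_iT_i$, where $T_i$ is formed from two independent copies of $\zeta^{<i}$. By Lemma 2 and Minkowski's inequality, the sum of these conditional variances is within $O(n^{-1/2})$ of its mean in $L_2$. That mean equals $1$ by (4.2). The theorem of Heyde and Brown completes the proof. ∎

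*Proof of Theorem 1.* By Lemma 3 and Jensen's inequality,
$$\sqrt n\|\mathcal UP\|_{L_4}\lesssim1,\qquad \sqrt n\|\mathcal UP-\mathcal UP_1\|_{L_2}\lesssim\varepsilon. \tag{5.1}$$
In particular $\sigma\lesssim1$. Note also that $\mathcal UP_1=Dg(\theta)[\bar W-\theta]$.

Given the data, the replicates are i.i.d. Thus $\hat g-{\rm Re}\,\mathbb E^*g^*$ is conditionally centered. By Lemma 4, its second moment is at most $\mathbb E|g^*|^2/R\lesssim(nR)^{-1}$. Combining this with Lemma 4 and (4.2) proves (1.5). It also gives
$$\sqrt n\|\hat g-\mathcal UP\|_{L_2}\lesssim R^{-1/2}+n^{-1}. \tag{5.2}$$
Bounds (5.1) and (5.2) imply (1.7).

For (1.6), write
$$\frac{\hat\sigma^2}{n}=-{\rm Re}\binom R2^{-1}\sum_{b<b'}\frac12(g^*_b-g^*_{b'})^2.$$
Given the data, this is a $U$-statistic of order two in the replicates. Its conditional mean is ${\rm Re}\,V^*$, where $V^*:=(\mathbb E^*g^*)^2-\mathbb E^*(g^*)^2$. Its conditional variance is at most $CR^{-1}\mathbb E^*|g^*|^4$. By Lemma 4,
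$$\|\hat\sigma^2-n\,{\rm Re}\,V^*\|_{L_2}\lesssim R^{-1/2},\qquad n\|V^*-V\|_{L_2}\lesssim n^{-1/2}.$$
Lemma 5 now gives (1.6).

For (1.8), put $t:=(R^{-1}+n^{-1})^{1/3}$. We may assume $t\le1/2$. By (5.2), (1.6) and Chebyshev's inequality, the bounds
$$\sqrt n\,|\hat g-\mathcal UP|/\sigma\le t,\qquad |\hat\sigma/\sigma-1|\le t$$
hold outside an event of probability $\lesssim_{\sigma_0}t$. Also
$$\sup_x|\Phi(x\pm t(1+|x|))-\Phi(x)|\le Ct.$$
So (1.8) follows from Lemma 6.

Finally, by (2.2),
$$\mathbb P\{\|\theta^*-\theta\|\ge1\}\le\mathbb P\{\chi=0\}+(16\varepsilon)^q\lesssim n^{-3}.$$
If $R\le n^2$, changing $g$ outside the ball therefore affects (1.3) with probability $\lesssim n^{-1}$. This proves the last claim. ∎

## 6. Moment bounds for multilinear forms of rank one operators

We now prove Proposition 1. The main tool is a deterministic inequality.

**Lemma 7.** *Let $x_1,\dots,x_N\in\mathbb H$ and $y_i:=x_i\otimes x_i-\Sigma$. For every real $k$-linear form $A$ with $\|A\|\le1$,*
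$$\sum_{i\le N}|A[y_i,\dots,y_i]|\le\Bigl(\Bigl\|\sum_{i\le N}x_i\otimes x_i\Bigr\|+N\|\Sigma\|\Bigr)^k.$$

*Proof.* Let $\eta_i$ be the sign of $A[y_i,\dots,y_i]$. For $l<k$, let $e_{li}$ be independent random signs, and put $e_{ki}:=\eta_i\prod_{l<k}e_{li}$. Then
$$\mathbb EA\Bigl[\sum_ie_{1i}y_i,\dots,\sum_ie_{ki}y_i\Bigr]=\sum_i\eta_iA[y_i,\dots,y_i].$$
Each argument on the left has norm at most $\|\sum_ix_i\otimes x_i\|+N\|\Sigma\|$. ∎

*Proof of Proposition 1.* Constants in this proof depend only on $K$. We take $\|A\|\le1$.

**Case (a).** By scaling, assume $\|\Sigma\|=1$. Part (i) of the assumption is (1.1).

For part (ii), let $k\le q\le r$ and $N:=\lceil r/k\rceil$. Take $N$ independent copies of $X$, and put
$$\alpha_i:=|A[Y_i,\dots,Y_i]|,\qquad Z:=\Bigl\|\sum_{i\le N}X_i\otimes X_i\Bigr\|+N.$$
Independence, the inequality of arithmetic and geometric means, and Lemma 7 give
$$\|\alpha_1\|_{L_4}^{4N}=\mathbb E\prod_{i\le N}\alpha_i^4\le\mathbb E\Bigl(\frac1N\sum_i\alpha_i\Bigr)^{4N}\le N^{-4N}\,\mathbb EZ^{4kN}.$$
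By (1.1), $\|Z\|_{L_{4kN}}\le C(r+kN)\le Cr$. Hence
$$\|\alpha_1\|_{L_4}\le\frac kr(Cr)^k\le C'(C'r)^{k-1},$$
which is (ii).

**Case (b).** The map $H\mapsto\Sigma^{1/2}H\Sigma^{1/2}$ has norm $\|\Sigma\|$, so we may assume $\Sigma=I$.

We use Tikhomirov's theorem [25]. Suppose $\xi\in\mathbb R^d$ has second moment $I$ and $\sup_{\|u\|=1}\mathbb E|\langle\xi,u\rangle|^p\le L$ for some $p>2$. Then for $N\ge2d$ independent copies, with probability at least $1-1/d$,
$$\Bigl\|\frac1N\sum_i\xi_i\otimes\xi_i-I\Bigr\|\lesssim_{p,L}\frac{\max_i\|\xi_i\|^2}{N}+\Bigl(\frac dN\Bigr)^{1-2/p}\log^4\frac Nd+\Bigl(\frac dN\Bigr)^{1-2/(p\wedge4)}. \tag{6.1}$$

Take $p=20$ and $t:=C\sqrt{d/n}$. Then $\mathbb P\{\|\hat\Sigma-I\|>t\}\le1/d$, and $\|Y_i\|/n\le t$ a.s. Put
$$Z:=\max_{j\le n}\Bigl\|n^{-1}\sum_{i\le j}Y_i\Bigr\|.$$
Montgomery-Smith's maximal inequality for i.i.d. sums [21] gives
$$\mathbb P\{Z>30t\}\le9\,\mathbb P\{\|\hat\Sigma-I\|>t\}\le9/d.$$
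Stopping when the norm first exceeds $x$, we get $\mathbb P\{Z>x+31t\}\le(9/d)\,\mathbb P\{Z>x\}$. Therefore
$$\mathbb EZ^q\le(31t)^q\sum_{j\ge0}(j+1)^q(9/d)^j\le(Ct)^q,$$
because $9/d\le d^{-1/2}$ and $q\le C\log d$. This proves (i).

For (ii), fix $x>0$ such that the event $G:=\{|A[Y,\dots,Y]|\ge x\}$ has probability $\delta>0$. Put $\lambda:=\delta^{1/5}/2$. Let $X'$ have the conditional law of $X$ given $G$ with probability $\lambda$, and the law of $X$ otherwise.

By Hölder's inequality, $\mathbb E(\langle X,u\rangle^4\mid G)\le K^{1/5}\delta^{-1/5}$ for unit $u$. So $X'$ has bounded fourth moments in all directions, its second moment lies between $I/2$ and $CI$, and $\|X'\|^2\le Kd$.

Take $2d$ independent copies of $X'$. After whitening, (6.1) with $p=4$ shows that $\|\sum_iX_i'\otimes X_i'\|\le Cd$ with probability at least $1-1/d$. With probability at least $1/2$, at least $\lfloor2\lambda d\rfloor$ of the copies lie in $G$. These two events intersect, so Lemma 7 gives $\lfloor2\lambda d\rfloor x\le(Cd)^k$.

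We also have $x\le(Cd)^k$, because $\|Y\|\le Cd$. Together these bounds give $\lambda dx\le(Cd)^k$, that is,
$$\mathbb P\{|A[Y,\dots,Y]|\ge x\}\le\Bigl(\frac{2(Cd)^k}{dx}\Bigr)^5.$$
Integrating the tail yields $\|A[Y,\dots,Y]\|_{L_4}\le C(Cd)^k/d$, which is (ii). ∎

## 7. Bounds on the iterated bias operator

This section proves Theorem 2. Constants may depend on $a,s,k$. We begin with polynomials.

**Lemma 8.** *Let $H(S)=A[S,\dots,S]$, where $A$ is an $l$-linear form with $\|A\|\le1$. If $r={\bf r}(\Sigma)\le n$, then*
$$|\mathcal B^jH(\Sigma)|\lesssim_{l,j}\|\Sigma\|^l(r/n)^j,\qquad j\ge1.$$

*Proof.* Write $x\odot y:=(x\otimes y+y\otimes x)/2$. For a pairing $\pi$ of $\{1,\dots,2l\}$, define
$$H_\pi(\Sigma):=\mathbb EA[x_1\odot x_2,\dots,x_{2l-1}\odot x_{2l}].$$
Here the two indices of each pair of $\pi$ carry the same $N(0,\Sigma)$ vector, and different pairs carry independent vectors. Thus $H=H_{\pi_0}$ for $\pi_0=\{\{1,2\},\{3,4\},\dots\}$.

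Let $c(\pi,\pi')$ be the number of cycles in the union of two pairings, and put $D(\pi,\pi'):=l-c(\pi,\pi')$. This is a metric: it is half the transposition distance between $\pi$ and $\pi'$ viewed as permutations.

In $H_\pi(\hat\Sigma)$, each pair of $\pi$ carries an observation whose index is averaged over $\{1,\dots,n\}$. In Wick's formula, a pairing $\pi'$ forces these indices to be constant along each cycle of $\pi\cup\pi'$. Hence
$$\mathcal TH_\pi=\sum_{\pi'}n^{-D(\pi,\pi')}H_{\pi'},\qquad \mathcal BH_\pi=\sum_{\pi'\ne\pi}n^{-D(\pi,\pi')}H_{\pi'}. \tag{7.1}$$

We claim that
$$|H_\pi(\Sigma)|\lesssim_l\|\Sigma\|^l\,r^{D(\pi_0,\pi)}. \tag{7.2}$$
Take $N:=\lceil r\rceil$ independent copies $(x_{1,i},\dots,x_{2l,i})$ of the tuple defining $H_\pi$, and put
$$S_b:=N^{-1}\sum_{i\le N}x_{2b-1,i}\odot x_{2b,i}.$$
Expand $\mathbb EA[S_1,\dots,S_l]$. A term survives only if the index $i$ is constant along each cycle of $\pi_0\cup\pi$. So this expectation equals $N^{-D(\pi_0,\pi)}H_\pi(\Sigma)$.

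By the Cauchy–Schwarz inequality, $\|S_b\|$ is at most the geometric mean of the norms of two sample covariances of size $N$. Thus (1.1) gives $\|S_b\|_{L_l}\lesssim_l\|\Sigma\|$, and Hölder's inequality proves (7.2).

Iterating (7.1) writes $\mathcal B^jH$ as a sum over boundedly many paths $\pi_0,\pi_1,\dots,\pi_j$ whose consecutive terms are distinct. A path of total length $L\ge j$ contributes $n^{-L}H_{\pi_j}(\Sigma)$. Since $D(\pi_0,\pi_j)\le L$, bound (7.2) shows that this is $\lesssim_l\|\Sigma\|^l(r/n)^L$. As $r\le n$, the lemma follows. ∎

*Proof of Theorem 2.*

**Step 1: a representation of the chain.** Let $\mathbb X:\mathbb R^n\to F$ be the operator with columns $X_1,\dots,X_n$. Let $G_1,G_2,\dots$ be independent $n\times n$ matrices with i.i.d. $N(0,1/n)$ entries, independent of the data. Put $V_0:=I$ and
$$V_j:=G_1\cdots G_jG_j^\top\cdots G_1^\top,\qquad \hat\Sigma^{(j+1)}:=n^{-1}\mathbb XV_j\mathbb X^*.$$
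Given $\mathbb X$, the columns of $\mathbb XG_1$ are i.i.d. $N(0,\hat\Sigma)$, and likewise at later steps. So $\hat\Sigma^{(j)}$, started at $\hat\Sigma^{(0)}=\Sigma$, is the Markov chain with transition operator $\mathcal T$.

For $j\le k$ and $p\lesssim n$, we have
$$\mathbb EV_j=I,\qquad \|V_j\|_{L_p}\lesssim1,\qquad \|n^{-1}{\rm tr}V_j-1\|_{L_p}\lesssim\sqrt{p/n}.$$
The second bound follows from the standard moment bound for the norm of a Gaussian matrix. The third follows by applying Bernstein's inequality to ${\rm tr}V_j-{\rm tr}V_{j-1}$, conditionally on $G_1,\dots,G_{j-1}$.

Let $\mu_i$ be the eigenvalues of $V_j$. By rotation invariance of $\mathbb X$, conditionally on $V_j$ the difference $\hat\Sigma^{(j+1)}-\Sigma$ has the law of
$$n^{-1}\sum_i\mu_i(X_i\otimes X_i-\Sigma)+(n^{-1}{\rm tr}V_j-1)\Sigma.$$
The convexity argument for (2.2), together with (1.1), gives
$$\|\hat\Sigma^{(j+1)}-\Sigma\|_{L_p}\lesssim\sqrt{(r+p)/n},\qquad j\le k,\quad p\lesssim n. \tag{7.3}$$

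**Step 2: the bias.** Summing the geometric series gives
$$\mathbb Eg_k(\hat\Sigma)-g(\Sigma)=(-1)^k\mathcal B^{k+1}g(\Sigma).$$
Let $Q$ be the Taylor polynomial of $g$ at $\Sigma$ of degree $\lceil s\rceil-1$, so that $|g(S)-Q(S)|\lesssim\|S-\Sigma\|^s$. Expanding $(\mathcal T-\mathcal I)^{k+1}$ and using (7.3),
$$|\mathcal B^{k+1}(g-Q)(\Sigma)|\lesssim\max_{j\le k+1}\mathbb E\|\hat\Sigma^{(j)}-\Sigma\|^s\lesssim(r/n)^{s/2}.$$
Since $\|\Sigma\|\le a$, the homogeneous parts of $Q$ about the origin are given by forms of bounded norm. Lemma 8 gives $|\mathcal B^{k+1}Q(\Sigma)|\lesssim(r/n)^{k+1}$.

**Step 3: the fluctuations.** Put $h(S):=g(S)-g(\Sigma)-Dg(\Sigma)[S-\Sigma]$, so that $\|Dh(S)\|\le\|S-\Sigma\|^\omega$. We can write $g_k=\sum_{j\le k}c_j\mathcal T^jg$ with $\sum_jc_j=1$ and $\sum_j|c_j|\lesssim1$. Since $\mathbb EV_j=I$, the variable to be bounded in the theorem equals
$$\sum_{j\le k}c_j\,\mathbb E\bigl[h(n^{-1}\mathbb XV_j\mathbb X^*)\mid\mathbb X\bigr].$$
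Its mean was bounded in Step 2.

Fix $V_j$. A unit vector of the Cameron–Martin space of $\mathbb X$ has norm at most $\|\Sigma\|^{1/2}$ as an operator $\mathbb R^n\to F$. Also $\|\mathbb X\|^2=n\|\hat\Sigma\|$. Therefore the gradient of $\mathbb X\mapsto h(n^{-1}\mathbb XV_j\mathbb X^*)$ along this space has norm at most
$$2n^{-1/2}\|\Sigma\|^{1/2}\|\hat\Sigma\|^{1/2}\|V_j\|\,\|\hat\Sigma^{(j+1)}-\Sigma\|^\omega.$$
Apply the Maurey–Pisier inequality $\|\Psi-\mathbb E\Psi\|_{L_p}\le C\sqrt p\,\|\nabla\Psi\|_{L_p}$ conditionally on $V_j$, and then average over $V_j$. By the inequalities of Jensen and Hölder, and by (7.3), the centered sum has $L_p$-norm
$$\lesssim\sqrt{p/n}\,\bigl((r+p)/n\bigr)^{\omega/2}.$$
Together with Step 2, this proves the theorem. ∎

## 8. Lower bound

*Proof of Proposition 2.* Put $\tau^2:=\delta^2\wedge(\sqrt{d-1}/n)$. Let $v$ have independent coordinates $\pm(d-1)^{-1/2}$ in an orthonormal basis of $u^\perp$, and let $H_v:=\tau(u\otimes v+v\otimes u)$. Then
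$$\|H_v\|=\tau,\qquad g(I+H_v)=\tau^2,\qquad g(I)=0.$$

Let $L$ be the density of the mixture of the laws $N(0,I+H_v)^{\otimes n}$ with respect to $N(0,I)^{\otimes n}$. Let $v'$ be an independent copy of $v$. The operator $H_vH_{v'}$ has the eigenvalue $\tau^2\langle v,v'\rangle$ twice, and its other eigenvalues vanish. Gaussian integration gives
$$\mathbb E_IL^2=\mathbb E\det(I-H_vH_{v'})^{-n/2}=\mathbb E(1-\tau^2\langle v,v'\rangle)^{-n}.$$
Since $\tau^2\le1/4$,
$$\mathbb E_IL^2\le\mathbb Ee^{2n\tau^2|\langle v,v'\rangle|}\le2e^{2n^2\tau^4/(d-1)}\le2e^2.$$

Suppose $T$ has maximal $L_2$-error $\Delta$. Then $|\mathbb E_I(LT)-\tau^2|\le\Delta$. By the Cauchy–Schwarz inequality, $|\mathbb E_I(LT)|\le\sqrt2\,e\,\Delta$. Hence $\tau^2\le(1+\sqrt2\,e)\Delta\le5\Delta$. ∎
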